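# Localization in dimension two and a diffusive bound in every dimension for Anderson models with Cauchy disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real discrete Schrödinger operators whose potential is an arbitrary background plus an arbitrarily weak i.i.d. Cauchy term. On $\mathbb Z^2$, and on every graph of at most two-dimensional growth at all scales, we prove exponential and dynamical localization at all energies and every disorder strength. On $\mathbb Z^d$, for every $d$, the mean square displacement grows at most linearly for all times. Recurrent graphs carry no absolutely continuous spectrum, and the localization length of a strip is at most linear in its width. For Gaussian potentials we bound the conductivity up to a subpolynomial factor.

## 1. Results

Sadel [1] showed that the Anderson model on antitrees changes spectral type at two-dimensional growth. Antitrees have a single propagating channel. They are a test case for the prediction of scaling theory [2, 3]: in dimension at most two any disorder localizes all states, and in higher dimensions transport is at most diffusive. We prove both statements for potentials with a Cauchy part.

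Let $X$ be countable and let $A$ be a bounded real symmetric operator on $\ell^2(X)$ with zero diagonal. Let $W:X\to\mathbb R$ be **arbitrary**, let $\gamma>0$, and let the $\omega_x$ be independent with density $1/\pi(1+v^2)$. Put
$$H=A+W+\gamma\omega,\qquad D(\varphi)=\sum_{x,y}A_{xy}^2|\varphi_x-\varphi_y|^2 .$$
The case $W=0$ is the Lloyd model. Taking $W$ i.i.d. gives the Anderson model with any single-site law convolved with a Cauchy law of any width.

We use two geometric conditions.

* **(G)** $X$ has an integer-valued pseudometric $d$ with $\sup_x|B(x,1)|<\infty$. We have $A_{xy}=0$ for $d(x,y)>1$ and $\sum_y|A_{xy}|\le N$. For $R\ge1$, every ball of radius $6R$ is covered by $N$ balls of radius $R$.
* **(2D)** Condition (G) holds and $d$ is a metric. For $1\le L\le R$, a ball of radius $R$ contains at most $N(R/L)^2$ points at mutual distances $\ge L$.

Condition (2D) covers bounded finite-range hopping on $\mathbb Z^2$, on slabs, on any uniformly discrete subset of the plane, and on Ahlfors $\alpha$-regular graphs with $\alpha\le2$.

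Write $H_\Lambda$ for the restriction of $H$ to $\Lambda$. We call $H$ *localized with length $\xi$* if it almost surely has an orthonormal basis of exponentially decaying eigenfunctions, and
$$\mathbb E\,|(H_\Lambda-E)^{-1}_{xy}|^{1/3}\le Ce^{-d(x,y)/\xi},\qquad 
\mathbb E\sup_{|f|\le1}|(f1_I)(H)_{xy}|\le C(1+|I|)e^{-d(x,y)/\xi}$$
for all finite $\Lambda$, all real $E$ and all bounded open intervals $I$.

**Theorem 1 (dimension two).** Assume (2D). For every $\gamma>0$ and every $W$, the operator $H$ is localized. The constants $C$ and $\xi$ depend only on $N$ and $\gamma$.

**Theorem 2 (diffusive bound).** For every $X,A,W$, all real $\varphi,E,t$ and all $\eta>0$,
$$\sum_{x,y}\mathbb E|(e^{-itH})_{xy}|^2(\varphi_x-\varphi_y)^2\le\frac{2|t|}{\gamma}D(\varphi),$$
$$\eta^2\sum_{x,y}\mathbb E|(H-E-i\eta)^{-1}_{xy}|^2(\varphi_x-\varphi_y)^2\le\frac{D(\varphi)}{\gamma^2}.$$
In particular, if $A$ is the adjacency operator of $\mathbb Z^d$ and $W$ is stationary and independent of $\omega$, then
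$$\sum_x|x|^2\,\mathbb E|(e^{-itH})_{x0}|^2\le\frac{4d\,|t|}{\gamma},\qquad 
\eta^2\sum_x|x|^2\,\mathbb E|(H-E-i\eta)^{-1}_{x0}|^2\le\frac{2d}{\gamma^2}.$$

The last inequality says that the Kubo–Greenwood conductivity is finite at every energy.

**Theorem 3 (electrical criteria).**

(a) Suppose the network with conductances $A_{xy}^2$ is recurrent: for each $x$, the infimum of $D(\varphi)$ over finitely supported $\varphi$ with $\varphi_x=1$ is zero. Then $H$ almost surely has no absolutely continuous spectrum.

(b) Assume (G). There is $c=c(N,\gamma)>0$ with the following property. Let $R\ge1$ be an integer. Suppose that for every $o$ there is $\varphi$ with $\varphi=1$ on $B(o,R)$, $\varphi=0$ off $B(o,4R)$ and $D(\varphi)\le c$. Then $H$ is localized with length $17R$.

Here are three applications.

* On the strip $\mathbb Z\times\{1,\dots,m\}$ with the horizontal pseudometric, a linear cutoff has $D(\varphi)\le Cm/R$. So the localization length is at most $C(\gamma)m$.
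* On the Sierpiński simplex graphs the capacity of annuli tends to zero uniformly, so all states are localized. This is the Cauchy case of a conjecture of Shou, Wang and Zhang [4].
* On Sadel's antitrees a radial function has $D(\varphi)=2\sum_n(\varphi_{n+1}-\varphi_n)^2$. By (a), any Cauchy perturbation destroys the absolutely continuous phase found in [1].

Two further results concern laws without Cauchy tails.

**Theorem 4 (light tails).** Let $H=A+V$ on $\mathbb Z^d$, with $A$ the adjacency operator and $V$ i.i.d. with density $\rho$. Suppose $(1+v^2)\rho(v)$ is integrable and Lipschitz, and $\rho(v)\ge ce^{-C|v|^\alpha}$ for some $\alpha>0$. Then, for $E$ in a bounded set and $0<\eta<1$,
$$\eta^2\sum_x|x|^2\,\mathbb E|(H-E-i\eta)^{-1}_{x0}|^2\le C\exp\Big(C\int_0^{\log(1/\eta)}(1+s)^{-1/\alpha}\,ds\Big).$$

The right side is bounded if $\alpha<1$. For Gaussian disorder of any strength it is at most $Ce^{C\sqrt{\log(1/\eta)}}$. Ballistic motion corresponds to $1/\eta$.

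**Corollary 5.** Consider the compactly supported densities for which the Anderson model on $\mathbb Z^2$ almost surely has a basis of exponentially decaying eigenfunctions. They are $L^1$-dense among all probability densities.

### Previous work and scope

The established localization theorems on $\mathbb Z^d$, $d\ge2$, require large disorder or extreme energies [5, 6]. The recent papers [4, 7] list complete localization on $\mathbb Z^2$ as open. On the Sierpiński gasket, localization at weak disorder was known near the bottom of the spectrum [4]. For strips, the best bound on the localization length was Bourgain's $e^{Cm\log m}$ [8], and a polynomial bound is listed as a conjecture in [9].

Diffusion at coupling $\lambda\to0$ is known up to times $\lambda^{-2-\kappa}$ [10, 11]. At fixed disorder and outside the localized regime, I know of no earlier all-time upper bound with an exponent below the ballistic one.

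An OpenAI preprint of October 2026 claims absolutely continuous spectrum at weak disorder for $d\ge3$; see [12]. I also recall, but have not been able to verify, a companion announcement of pure point spectrum on $\mathbb Z^2$ for uniformly distributed potentials. Neither statement contains any result above, and neither is used here.

I do not treat the uniform or Bernoulli laws, prove a diffusive lower bound, or obtain the predicted size of $\xi$. The two conjectures of [1], which concern bounded potentials, are not addressed.

### Method and credits

Cauchy disorder can be traded for absorption, as observed by Lloyd [13]. A Brownian interpolation of the Cauchy model appears in [14]. Absorbing sites act like Büttiker's probes [15], and the link between a one-channel probe and a random phase is known in physics [16].

We show that trading absorption back for disorder makes a conductance into a supermartingale (Section 2). We then show that it loses a definite amount in any long conductor (Section 4). That step resembles the randomized vertex elimination of [17]. In two dimensions the conductance is bounded at every scale, so these losses exhaust it (Section 5). Finally, small conductance implies localization, as Thouless proposed [18] (Section 6).

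## 2. Closing a terminal

A *system* consists of a finite set $\Lambda\subset X$, a matrix $h=A_\Lambda+{}$(real diagonal), and finitely many *terminals*. Terminal $a$ has a site $x_a$ and a parameter $\sigma_a=v_a-i\gamma_a$, with $v_a$ real and *width* $\gamma_a\ge0$. It is *open* if $\gamma_a>0$.

Terminals are *active* or *passive*, and only active ones will be changed. Every site carries an open passive terminal. Let $\Gamma_x>0$ be the total width at $x$, and put
$$G=\Big(h+\sum_a\sigma_a|x_a\rangle\langle x_a|\Big)^{-1},\qquad S_{ab}=\delta_{ab}+2i\sqrt{\gamma_a\gamma_b}\,G_{x_ax_b}.$$
We have $G^T=G$ and $\operatorname{Im}G=G^*\Gamma G=G\Gamma G^*$. Hence $S$ is **symmetric and unitary**, and $\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1$. Terminals of width zero decouple from $S$, and we absorb them into $h$.

For a complex function $f$ on the terminals define
$$e_z(f)=\sum_a|S_{az}|^2|f_a-f_z|^2,\qquad j_z(f)=\sum_a|S_{az}|^2(f_a-f_z),$$
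$$\mathcal E(f)=\sum_ze_z(f)=\|[f,S]\|_{HS}^2 .$$
Thus $\sqrt{\mathcal E}$ is a seminorm. If $f$ depends only on the site and $K=[A_\Lambda,f]$, then $[f,G]=GKG$ gives
$$\mathcal E(f)=4\sum_{x,y}\Gamma_x\Gamma_y|G_{xy}|^2|f_x-f_y|^2=4\operatorname{Tr}(K^*\operatorname{Im}G\,K\operatorname{Im}G)\le\frac{4D(f)}{\min_x\Gamma_x^2}.\tag{1}$$

**Lemma 6.** Let $z$ be an open active terminal. Put $r=S_{zz}$, $\tau=1-|r|^2$ and $s_a=S_{az}$ for $a\ne z$. Then $\tau>0$. For $|w|\le1$, $w\neq1$, replace $\sigma_z$ by
$$\sigma(w)=v_z-i\gamma_z\frac{1+w}{1-w},$$
and put $k=w/(1-wr)$. Mark the new quantities by primes. For $a,b\ne z$,
$$G'=G+2i\gamma_zk\,G|x_z\rangle\langle x_z|G,\qquad S'_{ab}=S_{ab}+ks_as_b,\tag{2}$$
$$|S'_{az}|^2=|s_a|^2\frac{1-|w|^2}{|1-wr|^2}=|s_a|^2\big(1+2\operatorname{Re}(rk)-\tau|k|^2\big).\tag{3}$$
Moreover, there is $\beta$ independent of $w$, with $|\beta|\le2e_z(f)$, such that
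$$\mathcal E'(f)-\mathcal E(f)=2\operatorname{Re}(\beta k)-2|j_z(f)|^2|k|^2.\tag{4}$$

*Proof.* Since $\operatorname{Im}G_{x_zx_z}>0$, the passive terminal at $x_z$ has $s_a\ne0$. So $\tau=\sum_a|s_a|^2>0$. The rank-one resolvent formula and the identity
$$1+(\sigma(w)-\sigma_z)G_{x_zx_z}=\frac{1-wr}{1-w}$$
give (2) and (3).

For (4), assume $f_z=0$ and write $e=e_z(f)$, $j=j_z(f)$. By (3), the pairs containing $z$ change $\mathcal E$ by $4e\operatorname{Re}(rk)-2e\tau|k|^2$. By (2), the other pairs change it by
$$2\operatorname{Re}\Big(k\sum_{a,b\ne z}\bar S_{ab}s_as_b|f_a-f_b|^2\Big)+|k|^2(2\tau e-2|j|^2).$$
Unitarity gives $\sum_{b\ne z}\bar S_{ab}s_b=-\bar s_ar$. The double sum is therefore $-2re+\beta$, where
$$\beta=-2\sum_{a,b\neq z}\bar S_{ab}(s_af_a)(s_b\bar f_b).$$
Since $\|S\|=1$, we have $|\beta|\le2e$. Adding the two contributions gives (4). ∎

To *close* $z$ is to take $w$ uniform on the unit circle. This replaces $-i\gamma_z$ by a real Cauchy variable of scale $\gamma_z$. Then $\mathbb Ek=0$ and $\mathbb E|k|^2=1/\tau$, so
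$$\mathcal E(f)-\mathbb E\,\mathcal E'(f)=2|j_z(f)|^2/\tau\ \ge\ 2|j_z(f)|^2.\tag{5}$$

Suppose a set $Z$ of terminals is closed, and let $w$ be the diagonal matrix of their phases, extended by zero. For almost every $w$, the Woodbury formula gives
$$S'=S(1-wS)^{-1}=S+S_{\cdot Z}(1-wS_{ZZ})^{-1}wS_{Z\cdot}\quad\text{off }Z.\tag{6}$$

To *relax* a site from width $\Gamma$ to $\Gamma'\in(0,\Gamma)$, split it into a passive terminal of width $\Gamma'$ and an active one of width $\Gamma-\Gamma'$, and close the active one. Successive relaxations compose, because scales add for sums of independent Cauchy variables. By (1) and (5):

> **Monotonicity.** Relaxing sites does not increase $\mathbb E\,\mathcal E(f)$ for any function $f$ of the site.

The resolvent $(H_\Lambda-E-i\varepsilon)^{-1}$ arises from $h=A_\Lambda+W-E$, with all widths $\gamma+\varepsilon$, by relaxing every site to $\varepsilon$. If the sites of $O\subset\Lambda$ are left unrelaxed, we call the result $G^O$. It is the same resolvent with $\gamma\omega_x$ replaced by $-i\gamma$ on $O$. By (2), $G^{O'}$ is a conditional expectation of $G^O$ whenever $O\subset O'$.

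## 3. Proofs of Theorems 2 and 3(a)

As $\Lambda\uparrow X$, $H_\Lambda\to H$ in the strong resolvent sense. So upper bounds pass to infinite volume by Fatou's lemma.

*Proof of Theorem 2.* The resolvent bound follows from (1) and monotonicity.

For the dynamical bound, suppose all widths equal $\eta$. Let $\lambda_n$ be the eigenvalues of the real Hamiltonian and put $u_{nm}=\lambda_n-\lambda_m$. In the eigenbasis,
$$\frac14\int_{\mathbb R}\mathcal E(\varphi)\,dE=\sum_{n,m}|K_{nm}|^2\frac{2\pi\eta}{u_{nm}^2+4\eta^2}\le\frac{\pi D(\varphi)}{2\eta}.\tag{7}$$
Take $\eta=1/|t|$. Since $K_{nm}=u_{nm}\varphi_{nm}$ and $|e^{itu}-1|^2/u^2\le8t^2/(4+t^2u^2)$,
$$\|[\varphi,e^{-itH_\Lambda}]\|_{HS}^2\le\frac{|t|}{\pi}\int\mathcal E(\varphi)\,dE .$$
Take expectations, apply monotonicity, and use (7) at the initial width $\gamma+\eta$. The result is $2|t|D(\varphi)/\gamma$.

On $\mathbb Z^d$ take $\varphi_x=L^{1-d/2}g(x/L)$, where $g\in C_c^\infty$ is radial and $\int(\partial_1g)^2=1$. As $L\to\infty$, we have $\sum_x(\varphi_{x+v}-\varphi_x)^2\to|v|^2$ and $D(\varphi)\to2d$. Stationarity and Fatou's lemma give the last two bounds. ∎

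*Proof of Theorem 3(a).* Fix $x$ and work at $E+i\eta$. Write $G_{xx}=1/(\gamma\omega_x-\Sigma)$, so that $G^{\{x\}}_{xx}=-1/(i\gamma+\Sigma)$. The identity $\operatorname{Im}G=G^*\Gamma G$ gives
$$|G^{\{x\}}_{xx}|^2\operatorname{Im}\Sigma=\eta\sum_y|G^{\{x\}}_{xy}|^2 .$$
Let $\varphi$ be finitely supported with $\varphi_x=1$. By (1) and monotonicity, the terms with $y\notin\operatorname{supp}\varphi$ have total expectation at most $D(\varphi)/2\gamma^3$.

Each $G^{\{x\}}_{xy}=\mathbb E_{\omega_x}G_{xy}$ is the Stieltjes transform of a finite measure. So for almost every $E$ it almost surely has a finite boundary value, which is nonzero for $y=x$. The finitely many terms with $y\in\operatorname{supp}\varphi$ therefore vanish as $\eta\downarrow0$.

Fatou's lemma and recurrence now give $\operatorname{Im}\Sigma(E+i0)=0$. Thus, almost surely, $\operatorname{Im}G_{xx}(E+i0)=0$ for almost every $E$ and every $x$. ∎

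## 4. A strict loss of conductance

In this section $\varphi$ is a real function on the terminals of a system. The function $\chi$ takes values in $[0,1]$ and vanishes on passive terminals. For $0<\theta\le1$ put
$$f=\theta\chi e^{i\varphi/\theta},\qquad U=\mathcal E(\varphi)+\mathcal E(\chi).$$
Define the *loss*
$$\ell=\mathcal E(\varphi)-\mathbb E\big[\mathcal E(\varphi)\text{ after closing all active terminals}\big]\ \ge 0 .$$
Roughly, $\mathcal E(f)$ measures the part of $\mathcal E(\varphi)$ carried by jumps of size at most $\theta$ between active terminals.

**Proposition 7.** Let $0<\delta\le1\le M$ and $\theta=\delta/100M$. If $U\le M$ and $\mathcal E(f)\ge\delta$, then $\ell\ge c(\delta,M)>0$.

The constant does not depend on the number of terminals. We first prove a bound that does, and then reduce to boundedly many terminals.

**Lemma 8.** If there are at most $n$ open active terminals, then $\mathcal E(f)\le7\theta U+Cn^3\sqrt\ell$, with $C$ absolute.

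*Proof.* Let $I$ be the set of open active terminals, $P$ the set of passive ones, and $\Phi=S^*\varphi S-\varphi$. We claim that
$$\Phi_{ab}S_{bc}S_{ca}=O(\sqrt\ell)\qquad(a,b,c\in I).\tag{8}$$

Close a set $Z\subset I\setminus\{a\}$ with $|Z|\le2$, and let $u=(1-wS)^{-1}\delta_a$. This vector is supported on $Z\cup\{a\}$, and $|u_z|=|(Su)_z|$ on $Z$. By (6), the new column $a$ of the scattering matrix is $Su$ restricted to the complement of $Z$. Hence the new value of $j_a(\varphi)$ is
$$\langle Su,(\varphi-\varphi_a)Su\rangle-\langle u,(\varphi-\varphi_a)u\rangle=\langle u,\Phi u\rangle .$$
Closing $a$ next and then the remaining terminals, we get $\mathbb E|\langle u,\Phi u\rangle|^2\le\ell/2$ from (5).

The vector $q=\det(1-wS)\,u$ is a polynomial of degree at most one in each $w_z$, with constant term $\delta_a$. Since $|\det(1-wS)|\le4$, every Fourier coefficient of $\langle q,\Phi q\rangle$ is $O(\sqrt\ell)$. The coefficient of $\prod_{z\in Z}w_z$ is the same as in $(\Phi q)_a$.

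For $Z=\emptyset$ this gives $\Phi_{aa}=O(\sqrt\ell)$. For $Z=\{b\}$ we have $q_b=w_bS_{ba}$, so $\Phi_{ab}S_{ba}=O(\sqrt\ell)$. This proves (8) when two indices coincide.

For $Z=\{b,c\}$ the top coefficient of $q_b$ is $S_{bc}S_{ca}-S_{cc}S_{ba}$, and symmetrically for $q_c$. Using the previous cases, the two numbers
$$\Phi_{ab}S_{bc}S_{ca}\quad\text{and}\quad\Phi_{ac}S_{cb}S_{ba}$$
have sum $O(\sqrt\ell)$. Their product is $(\Phi_{ab}S_{ba})(\Phi_{ac}S_{ca})S_{bc}^2=O(\ell)$. So both are $O(\sqrt\ell)$, which proves (8).

Now put
$$\psi(v)=\frac{v}{1+v^2/\theta^2}=\theta\int_0^\infty e^{-s}\sin(sv/\theta)\,ds,\qquad Y_{ab}=\psi(\varphi_a-\varphi_b)S_{ab}\quad(a,b\in I).$$
The integral expresses $Y$ through unitary conjugates of $S_{II}$, so $\|Y\|\le\theta$. We have
$$|f_a-f_b|\le\theta|\chi_a-\chi_b|+\min(\chi_a,\chi_b)\min(|\varphi_a-\varphi_b|,2\theta)$$
and $\min(|v|,2\theta)^2\le5v\psi(v)$. Since $(\varphi_a-\varphi_b)S_{ab}=(S\Phi)_{ab}$, it follows that
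$$\mathcal E(f)\le2\theta^2\mathcal E(\chi)+10\sum_{a,b\in I}\sum_c\chi_a\bar Y_{ab}S_{ac}\Phi_{cb}.$$
The terms with $c\in I$ sum to $O(n^3\sqrt\ell)$ by (8). The sum of those with $c\in P$ has modulus at most
$$\|Y\|\,\|\chi S_{IP}\|_{HS}\|\Phi\|_{HS}\le\theta\sqrt{\mathcal E(\chi)\mathcal E(\varphi)}\le\theta U/2 .\qquad∎$$

*Proof of Proposition 7.*

**Half-closing.** Let $z$ be an open active terminal. In Lemma 6 choose $w_1$ with $|w_1|=1/3$ and $w_1r=|r|/3$. The Poisson kernel $p$ at $w_1$, relative to the uniform law on the circle, is at most $2$.

To *half-close* $z$, take $w=w_1$ with probability $1/2$, and otherwise take $w$ on the circle with density $2-p$. In the first case $z$ stays open. Closing it afterwards gives a phase with density $p$ in the original coordinate, by conformal invariance of harmonic measure. So half-closing followed by closing has the same law as closing.

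Since $k$ is holomorphic in $w$, a half-closing has $\mathbb Ek=0$. By (3),
$$\tau\,\mathbb E|k|^2=1-\frac4{(3-|r|)^2}=\frac{(1-|r|)(5-|r|)}{(3-|r|)^2}\le\tau .$$
Thus $\mathbb E|k|^2\le1$, however weakly $z$ is coupled.

**Greedy elimination.** Fix a large integer $n$. As long as $U\le2M$ and the number $m$ of open active terminals exceeds $n$, half-close the one that minimizes $e_z(\varphi)+e_z(\chi)$. Let $\epsilon_i\le2M/m$ be this minimum at step $i$. Each step lowers $m$ with probability $1/2$, so
$$\mathbb E\sum_i\epsilon_i^2\le\sum_{m>n}2(2M/m)^2\le8M^2/n .$$

For $g\in\{\varphi,\chi,f\}$, formula (4) writes the total change of $\mathcal E(g)$ as $\mathcal M(g)-\mathcal L(g)$. Here $\mathcal M(g)$ is the final value of a mean-zero martingale, and
$$\mathcal L(g)=2\sum_i|j_{z_i}(g)|^2|k_i|^2 .$$
Since $e_{z_i}(g)\le2\epsilon_i$, we have $\mathbb E\,\mathcal M(g)^2\le512M^2/n$. Also $\mathbb E\mathcal L(\chi)\le M$. If $\ell'$ is the loss of the final system, then $\mathbb E\mathcal L(\varphi)+\mathbb E\ell'=\ell$.

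Put $v=\varphi_a-\varphi_z$. Taylor's formula gives
$$\big|e^{-i\varphi_z/\theta}(f_a-f_z)-\theta(\chi_a-\chi_z)-i\chi_zv\big|\le|\chi_a-\chi_z||v|+v^2/2\theta .$$
Hence $|j_{z_i}(f)|\le\theta|j_{z_i}(\chi)|+|j_{z_i}(\varphi)|+\epsilon_i/\theta$, and
$$\mathbb E\mathcal L(f)\le3\Big(\theta^2M+\ell+\frac{16M^2}{n\theta^2}\Big).$$

We may assume $\ell\le\delta/1000$. Choose $n=n(\delta,M)$ so large that $\mathbb E\mathcal L(f)\le\delta/100$ and $\mathbb P(|\mathcal M(g)|>\delta/4)\le1/100$ for each $g$. With positive probability, all three $|\mathcal M(g)|$ and $\mathcal L(f)$ are at most $\delta/4$, and $\ell'\le2\ell$.

On this event the final system has $U\le2M$, so it has at most $n$ open active terminals. It also has $\mathcal E(f)\ge\delta/2$. Lemma 8 gives $\delta/2\le0.14\,\delta+Cn^3\sqrt{2\ell}$, which bounds $\ell$ from below. ∎

## 5. In two dimensions the conductance tends to zero

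Assume (2D). All constants in this section are uniform in $A,W,E,\Lambda,o$ and $\varepsilon$.

We need a Combes–Thomas bound with variable widths. Let $\kappa=1/4N$. Suppose $\lambda:\Lambda\to\mathbb R$ satisfies $|\lambda_x-\lambda_y|\le\kappa\min(\Gamma_x,\Gamma_y,1)$ whenever $A_{xy}\neq0$. Then
$$\Gamma_x\Gamma_y|G_{xy}|^2\le4e^{-2|\lambda_x-\lambda_y|}.\tag{9}$$
Indeed, $e^\lambda G^{-1}e^{-\lambda}=G^{-1}+T$ with $|T_{xy}|\le2\kappa|A_{xy}|\sqrt{\Gamma_x\Gamma_y}$. So $\|\Gamma^{-1/2}T\Gamma^{-1/2}\|\le1/2$, and a Neumann series gives (9).

Fix a point $o$ and an integer $R$. Let $\varphi_x$ be $d(o,x)$ truncated to the interval $[2R,3R]$, and let
$$\Omega=\{x\in\Lambda:R<d(o,x)\le4R\}.$$
Start with all widths equal to $\gamma+\varepsilon$. For $0<\eta\le\min(\gamma,1)$, *stage $\eta$* is the system obtained by relaxing $\Omega$ to width $\eta$. Let $F(\eta)=\mathbb E\,\mathcal E(\varphi)$ at stage $\eta$. By monotonicity and (1), $F$ is nondecreasing and $F\le C_0(N,\gamma)R^2$.

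**Proposition 9.** For each $\delta\in(0,1)$ there is $c>0$ with the following property. For every $\eta$ there are $\eta'\in(0,\eta)$ and $R_0$ such that, for $R\ge R_0$,
$$F(\eta)\ge\delta R^2\quad\Longrightarrow\quad F(\eta')\le F(\eta)-cR^2 .$$

*Proof.* Let $L$ be a large integer, depending on $\eta,\delta,N,\gamma$. Put $\eta'=\eta L^{-3}$ and $R_0=100L$. Call a quantity *negligible* if it is $O(e^{-c'L})$ as $L\to\infty$ with $\eta,\delta,N,\gamma$ fixed.

**Step 1: many balls conduct.** Take a maximal $L$-separated set $\{x_j\}$ in
$$\Omega'=\{x\in\Lambda:2R-L\le d(o,x)\le3R+L\}.$$
It has at most $16N(R/L)^2$ points. Write $B_j(m)=\Lambda\cap B(x_j,mL)$. The sets $B_j(1)$ cover $\Omega'$, and $B_j(10)\subset\Omega$.

Let $\chi_j$ and $\tilde\chi_j$ be $(1/L)$-Lipschitz cutoffs with values in $[0,1]$. The first equals $1$ on $B_j(2)$ and $0$ off $B_j(3)$. The second equals $1$ on $B_j(4)$ and $0$ off $B_j(5)$. Put
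$$\varphi_j=\tilde\chi_j\cdot(\varphi-\varphi_{x_j})/L,\qquad U_j=\mathcal E(\varphi_j)+\mathcal E(\chi_j).$$
These functions are $O(1/L)$-Lipschitz and supported on $O(L^2)$ sites. Monotonicity therefore gives $\mathbb EU_j\le M_0$ at stage $\eta$, with $M_0=M_0(N,\gamma)\ge1$ **independent of $\eta$**. Set
$$M=3M_0,\qquad\delta_1=\frac{\delta}{512N},\qquad\theta=\frac{\delta_1}{100M},\qquad f_j=\theta\chi_je^{i\varphi_j/\theta}.$$

By (9), the pairs with $d(x,y)>\theta L$ contribute a negligible multiple of $R^2$ to $\mathcal E(\varphi)$. Any other pair with $\varphi_x\ne\varphi_y$ lies in some $B_j(2)$, where
$$|f_j(x)-f_j(y)|^2\ge(\varphi_x-\varphi_y)^2/2L^2 .$$
Thus $\sum_j\mathbb E\,\mathcal E(f_j)\ge\frac\delta4(R/L)^2$.

Each term is at most $2\mathbb EU_j\le2M_0$. The terms below $4\delta_1$ sum to at most $\frac\delta8(R/L)^2$. So at least $\delta(R/L)^2/16M_0$ indices satisfy $\mathbb E\,\mathcal E(f_j)\ge4\delta_1$. By (2D), we can select a fraction at least $1/900N$ of them with centres more than $30L$ apart.

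Starting from stage $\eta$, relax the selected sets $B_j(3)$ to width $\eta'$, one after another. We show that each lowers $\mathbb E\,\mathcal E(\varphi)$ by a fixed multiple of $L^2$.

**Step 2: concentration.** Just before the turn of ball $j$, the widths equal $\eta$ on $B_j(10)$ and are at least $\eta'$ everywhere. Let $G^j$ be the resolvent of the system restricted to $B_j(9)$. By the resolvent identity, (9) for $G^j$, and $\|G\|\le1/\eta'$, the difference $G-G^j$ is negligible on $B_j(6)\times B_j(6)$.

Let $g\in\{\varphi_j,\chi_j,f_j\}$. Then $K=[A_\Lambda,g]$ is supported in $B_j(6)$ and has norm $O(1/L)$. Both at stage $\eta$ and just before the turn of ball $j$, the energy $\mathcal E(g)$ therefore differs negligibly from the same random variable,
$$4\operatorname{Tr}(K^*\operatorname{Im}G^j\,K\operatorname{Im}G^j).$$

This is a function of $O(L^2)$ independent potentials. Changing one of them changes $\operatorname{Im}G^j$ by a matrix of rank at most $2$ and norm at most $1/\eta$. So it changes the trace by $O(\eta^{-2}L^{-2})$. By the Efron–Stein inequality, the variance is $O(\eta^{-4}L^{-2})$. For large $L$, with probability at least $1/2$, we thus have
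$$U_j\le2M_0,\qquad\mathcal E(f_j)\ge3\delta_1\tag{10}$$
just before the turn of ball $j$.

**Step 3: loss for $\varphi_j$.** Split each site of $B_j(3)$ into a passive terminal of width $\eta'$ and an active one. Declare all other terminals passive. Let $\chi$ equal $\chi_j$ on active terminals and $0$ on passive ones, and let $f=\theta\chi e^{i\varphi_j/\theta}$.

The differences $\chi_j-\chi$ and $f_j-f$ are bounded by $1$. They are supported on $O(L^2)$ terminals, each of which satisfies
$$1-|S_{aa}|^2\le4\eta'|G_{x_ax_a}|\le4L^{-3}.$$
Their energies are therefore $O(1/L)$. On the event (10), Proposition 7 applies to $\varphi_j$ and $\chi$ with parameters $\delta_1,M$. Off this event the loss is nonnegative. So relaxing $B_j(3)$ lowers $\mathbb E\,\mathcal E(\varphi_j)$ by at least $c_1/2$, where $c_1=c(\delta_1,M)$.

**Step 4: loss for $\varphi$.** Write $(\varphi-\varphi_{x_j})/L=\varphi_j+g$. Then $g=0$ on $B_j(4)$ and $|g(y)|\le d(x_j,y)/L$.

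Apply (9) with $\lambda$ a function of $d(x_j,\cdot)$ that has slope $\kappa\eta$ on $[3L+1,4L]$ and slope $\kappa\eta'$ elsewhere. Since $1/\eta'$ is polynomial in $L$, the quantity $e_z(g)$ is negligible for every active $z$, throughout the relaxation of $B_j(3)$. By Cauchy–Schwarz, $|j_z(g)|^2\le\tau e_z(g)$. Hence
$$\frac{|j_z(\varphi)|^2}{L^2\tau}\ge\frac{|j_z(\varphi_j)|^2}{2\tau}-e_z(g).$$
Sum this over the $O(L^2)$ closings and use (5). For large $L$, the expectation of $\mathcal E(\varphi)$ drops by at least $c_1L^2/5$.

Summing over the selected balls gives a drop of $cR^2$, with $c$ independent of $\eta$. Relaxing the rest of $\Omega$ to $\eta'$ cannot increase the expectation. ∎

**Corollary 10.** For every $\delta>0$ there are $R$ and $\varepsilon_0>0$ such that
$$\mathbb E\,\|G^{P\cup Q}_{PQ}\|_{HS}^2\le\delta\tag{11}$$
for all $0<\varepsilon\le\varepsilon_0$, all $E,o,\Lambda$, and all $P\subset\Lambda\cap B(o,R)$ and $Q\subset\Lambda\setminus B(o,4R)$.

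*Proof.* Iterating Proposition 9 at most $1+C_0/c$ times gives $\varepsilon_0$ and $R$ with $F(\varepsilon_0)\le\delta R^2$. Now relax every site outside $P\cup Q$ to $\varepsilon$. By (1), the resulting system has $\mathcal E(\varphi)\ge8\gamma^2R^2\|G^{P\cup Q}_{PQ}\|_{HS}^2$. Since $\delta$ is arbitrary, (11) follows. ∎

## 6. Small conductance implies localization

The next lemma is a version of an estimate of Naboko; see [19]. What matters is that its constant does not depend on the size of the matrices.

**Lemma 11.** For matrices $Y_1,Y_2$, a contraction $T$, and $\zeta$ uniform on the unit circle,
$$\mathbb E\|Y_1(1-\zeta T)^{-1}Y_2\|_{HS}^{1/3}\le C\big(\|Y_1\|_{HS}\|Y_2\|_{HS}\big)^{1/3}.$$

*Proof.* By scaling and Fatou's lemma, assume $\|Y_i\|_{HS}=1$ and $\|T\|<1$. Put $B=(Y_1^*,Y_2)$ and $\Psi(\zeta)=B^*(1-\zeta T)^{-1}B$. The matrix in question is a block of $\Psi$.

We have $\operatorname{Re}\Psi\ge0$, and $\Psi(0)$ is Hermitian with trace $2$. So $\mathbb E\|\operatorname{Re}\Psi\|_{HS}\le2$. For Hermitian $g$, Kolmogorov's inequality for conjugate functions gives
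$$\mathbb E|\operatorname{Tr}g\Psi|^{1/3}\le C\big(\mathbb E|\operatorname{Tr}(g\operatorname{Re}\Psi)|\big)^{1/3}.$$
Averaging over a standard Gaussian Hermitian $g$ gives $\mathbb E\|\Psi\|_{HS}^{1/3}\le C$. ∎

**Proposition 12.** Assume (G). There is $\delta_0(N,\gamma)>0$ such that, if the conclusion of Corollary 10 holds for some integer $R\ge1$ with $\delta=\delta_0$, then $H$ is localized with length $17R$.

*Proof.* **Iteration.** Fix $E$ and $\varepsilon\le\varepsilon_0$. Let $u(n)$ be the supremum of $\mathbb E\|G^O_{PQ}\|_{HS}^{1/3}$ over all $o$, finite $\Lambda$, and sets
$$P\subset\Lambda\cap B(o,R),\qquad Q\subset\Lambda\setminus B(o,n),\qquad P\cup Q\subset O\subset\Lambda .$$
Since $G^O$ is a conditional expectation of $G^{P\cup Q}$, we have $u(4R)\le\delta_0^{1/6}$.

Let $n\ge11R$. Cut $\Lambda$ into $\Lambda_1=\Lambda\cap B(o,5R)$ and its complement $\Lambda_2$. Let $Z_1$ and $Z_2$ be the sites at distance $5R$ and $5R+1$ from $o$, and let $Z=Z_1\cup Z_2$. Put $\hat G=G^{O\cup Z}$, and let $\hat G^1,\hat G^2$ be the corresponding resolvents on $\Lambda_1,\Lambda_2$. The variables
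$$b_1=\|\hat G^1_{PZ_1}\|_{HS},\qquad b_2=\|\hat G^2_{Z_2Q}\|_{HS}$$
are independent.

The cut hopping is supported on $Z$ and has norm at most $N$. Also $\|\hat G_{ZZ}\|\le1/\gamma$. So the resolvent identity gives
$$\|\hat G_{PZ}\|_{HS}\le Cb_1,\qquad\|\hat G_{ZQ}\|_{HS}\le Cb_2,\qquad\|\hat G_{PQ}\|_{HS}\le Cb_1b_2,$$
with $C=C(N,\gamma)$. Close the terminals of width $\gamma$ on $Z'=Z\setminus O$. By (6),
$$G^O_{PQ}=\hat G_{PQ}+2i\gamma\,\hat G_{PZ'}(1-wS_{Z'Z'})^{-1}w\,\hat G_{Z'Q}.$$
The law of $w$ is invariant under $w\mapsto\zeta w$. Lemma 11 therefore gives
$$\mathbb E\|G^O_{PQ}\|_{HS}^{1/3}\le C\,\mathbb Eb_1^{1/3}\,\mathbb Eb_2^{1/3}.$$

The first expectation on the right is at most $u(4R)$. Covering $Z_2$ by $N$ balls of radius $R$ shows that the second is at most $Nu(n-7R)$. For small $\delta_0$ we obtain $u(n)\le\frac12u(n-7R)$. Hence $u(n)\le C2^{-n/7R}$ for $n\ge4R$.

**Green function.** Let $Z=\{x,y\}$. Closing its terminals changes $(G_{ZZ})^{-1}$ by a diagonal matrix, so
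$$G_{xy}=G^Z_{xy}\,\frac{\prod_{z\in Z}(1-w_z)}{\det(1-wS_{ZZ})}.$$
After the substitution $w\mapsto\zeta w$, the determinant is a product of at most two factors $1-\zeta\mu$ with $|\mu|\le1$. By Cauchy–Schwarz, its modulus to the power $-1/3$ has bounded mean. Using also $|G^Z_{xy}|\le1/\gamma$ at short distances, we get
$$\mathbb E|G_{xy}|^{1/3}\le C2^{-d(x,y)/7R}.\tag{12}$$
Leaving $x$ open gives the same bound for $G^{\{x\}}_{xy}$. Both bounds extend to $\varepsilon=0$ by Fatou's lemma.

**Dynamics.** We follow [20]. Let $\mu_{xy}$ be the spectral measures of $H_\Lambda$. The average $\mathbb E_{\omega_x}\mu_{xx}$ has Stieltjes transform $G^{\{x\}}_{xx}$, hence density $\frac\gamma\pi|G^{\{x\}}_{xx}(E)|^2$.

The ratio $q(E)=G_{xy}/G_{xx}=G^{\{x\}}_{xy}/G^{\{x\}}_{xx}$ does not depend on $\omega_x$. Almost surely $d\mu_{xy}=q\,d\mu_{xx}$, and $\int q^2d\mu_{xx}\le1$. Hölder's and Jensen's inequalities give
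$$\mathbb E|\mu_{xy}|(I)\le\Big(\mathbb E\int_I|q|^{1/3}d\mu_{xx}\Big)^{3/5}\le C\Big(\int_I\mathbb E|G^{\{x\}}_{xy}|^{1/3}dE\Big)^{3/5}\le C|I|^{3/5}e^{-d(x,y)/17R}.$$
Total variation on open sets is weakly lower semicontinuous, so the bound also holds for $H$.

Balls grow polynomially by (G). Hence, almost surely, $|\mu_{xy}|(I)$ decays exponentially in $y$ for every $x$ and every bounded $I$. The RAGE theorem gives pure point spectrum. The vectors $1_{\{E\}}(H)\delta_x$ decay exponentially and span the eigenspaces, so Gram–Schmidt gives the required basis. ∎

*Proof of Theorem 1.* Combine Corollary 10 and Proposition 12. ∎

*Proof of Theorem 3(b).* By (1) and monotonicity, $8\gamma^2\,\mathbb E\|G^{P\cup Q}_{PQ}\|_{HS}^2\le4D(\varphi)/\gamma^2$. Apply Proposition 12. ∎

*Proof of Corollary 5.* We use the finite-volume criterion of [21]. For i.i.d. potentials on $\mathbb Z^2$ with density bounded by $b$, there is $C_b$ with the following property. Suppose some square $\Lambda$ of side $L$ centred at $0$ satisfies
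$$C_bL^2\max_{\Lambda'\subset\Lambda}\ \max_{y\in\partial\Lambda}\ \mathbb E|(H_{\Lambda'}-E)^{-1}_{0y}|^{1/3}\le\tfrac12$$
for all $E$. Then the spectrum is almost surely pure point with exponentially decaying eigenfunctions.

Let $W$ be i.i.d. with a compactly supported density. By Theorem 1, the left side is at most $1/4$ for some $L$, with $b=2/\pi\gamma$. Now condition each $\omega_x$ on $|\omega_x|\le M$, where $M\ge1$. The density stays below $b$. The expectations grow by a factor at most $\mathbb P(|\omega_0|\le M)^{-|\Lambda|}$, which is below $2$ for large $M$. So the criterion still holds.

The resulting densities have compact support. As $M\to\infty$ and then $\gamma\to0$, they converge in $L^1$ to the density of $W$. ∎

## 7. Proof of Theorem 4

Work in a finite $\Lambda\subset\mathbb Z^d$ with a real function $\varphi$ and $h=A_\Lambda-E$. Give each site $z$ a passive terminal with parameter $-i\eta$ and an active terminal with parameter $\sigma_z$. Write $G_{zz}=1/(\sigma_z-\Sigma_z)$ and
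$$J_z=\sum_x\Gamma_x|G_{xz}/G_{zz}|^2(\varphi_x-\varphi_z)^2,\qquad n_z(M)=\frac{J_z}{|\Sigma_z+iM|^2}.$$
Neither $\Sigma_z$ nor $J_z$ depends on $\sigma_z$, and $\operatorname{Im}\Sigma_z>0$. If $\sigma_z=-iM$, the active terminal at $z$ has $e_z(\varphi)=4Mn_z(M)$.

**Step 1: the cost of a non-Cauchy closing.** Replace $\sigma_z=-i$ by a real variable of law $\nu$. On $|w|=1$ we have $\tau|k|^2=1+2\operatorname{Re}(rk)$. By (4) and $|j_z|^2\le\tau e_z$, the mean increase of $\mathcal E(\varphi)$ is at most $8e_z|\mathbb Ek|$. By (2), this equals
$$16J_z|\Delta_\nu(\Sigma_z)|,\qquad\text{where}\quad\Delta_\nu(\Sigma)=\int\frac{\nu(dv)}{v-\Sigma}+\frac1{\Sigma+i}.\tag{13}$$
For $\nu=\rho$ we have
$$(\Sigma+i)^2\Delta_\rho(\Sigma)=\int\frac{(v+i)^2\rho(v)}{v-\Sigma}\,dv-\int(v+i)\rho(v)\,dv .$$
This is bounded by our hypotheses, so $|\Delta_\rho|\le C|\Sigma+i|^{-2}$.

For $M\ge2$ choose a probability density $\nu_M(v)=b_M(v/M)/\pi(1+v^2)$. Here $b_M\ge0$ is even, equals $1$ on $[-1,1]$, vanishes off $[-3,3]$, and is bounded in $C^1$ uniformly in $M$. To construct it, cut off the Cauchy tail and restore its mass, of order $1/M$, with a bump. Partial fractions give
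$$\Delta_{\nu_M}(\Sigma)=\frac{T(\Sigma/M)}{1+\Sigma^2},\qquad T(\zeta)=\frac1\pi\int\frac{b_M(u)\,du}{u-\zeta}-i=\frac1\pi\int_{|u|\ge1}\frac{(b_M(u)-1)\,\zeta}{u^2-\zeta^2}\,du .$$
The function $T$ is uniformly bounded on the upper half-plane. It extends to an odd analytic function on the unit disc. It vanishes at $\pm i/M$, because $\Delta_{\nu_M}$ is analytic at $i$. Applying the maximum principle to $T(\zeta)/(\zeta^2+M^{-2})$ on $|\zeta|\le3/4$, we conclude that
$$|\Delta_{\nu_M}(\Sigma)|\le C|\Sigma+iM|^{-2}.\tag{14}$$

**Step 2: interpolation.** Put $M(p)=2+c(\log1/p)^{1/\alpha}$, with $c$ so small that $\nu_{M(p)}\le Cp^{-1/2}\rho$. Choose $p_0\in(0,1/2]$ with $\int_0^{p_0}\nu_{M(p)}\,dp\le\rho/2$. Set $\nu^p=\nu_{M(p)}$ for $p\le p_0$. For $p>p_0$ let $\nu^p$ be the fixed probability density that makes $\int_0^1\nu^p\,dp=\rho$.

Let the $\sigma_z$ be i.i.d. with law $p\,\delta_{-i}+\int_p^1\nu^q\,dq$. Put
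$$F(p)=\mathbb E\,\mathcal E(\varphi),\qquad n(p)=\sum_z\mathbb E\,n_z(1).$$
We have $F(1)\le4D(\varphi)$, and we want to bound $F(0)$.

Note that $\mathcal E(\varphi)=4\sum_z\Gamma_zJ_z|G_{zz}|^2$. The event $\sigma_z=-i$ has probability $p$. The event $|\sigma_z|\le1$ has probability bounded below, and on it $|G_{zz}|^2\ge\frac12|\Sigma_z+i|^{-2}$. Hence
$$n(p)\le CF(p)/\max(p,\eta).\tag{15}$$
By Step 1 and linearity, $-F'(p)\le Cn(p)$ for almost every $p$. Therefore $F(p_0)\le CD(\varphi)$ and $F(0)\le CF(\min(\eta,p_0))$. It remains to treat $\eta\le p\le p_0$, where (13) and (14) give
$$-F'(p)\le C\sum_z\mathbb E\,n_z(M(p)).\tag{16}$$

**Step 3: a local comparison.** We claim that, for $p\le p_0$ and $M\ge2$,
$$\sum_z\mathbb E\,n_z(M)\le\frac CM\big(n(p)+D(\varphi)\big).\tag{17}$$
Let $B$ consist of $z$ and its neighbours, and condition on the parameters outside $B$. Let $G^0$ and $e_x^0$, $x\in B$, be the resolvent and the energies of the active terminals when $\sigma=-i$ on all of $B$.

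In this state $|\Sigma_z|\le C$, so $|G^0_{zz}|\ge c$. By (2), changing $\sigma_z$ to $-iM$ has $|k|\le C$. Closing a neighbour has $\mathbb E|k|^2=1/\tau$. In either operation, at a terminal $b$, apply (2) and (3) together with
$$|s_x|^2\le\tau,\qquad(\varphi_a-\varphi_x)^2\le2(\varphi_a-\varphi_b)^2+2(\varphi_b-\varphi_x)^2 .$$
This gives $\mathbb Ee_x'\le C(e_x+e_b)$ for every $x\in B$. The single-site law is dominated by $\delta_{-i}$ plus a constant times the Cauchy law. Therefore
$$4M\,\mathbb E\,n_z(M)\le C\sum_{x\in B}\mathbb E\,e_x^0 .$$

Now $e^0_x=4\sum_y\Gamma_y|G^0_{xy}|^2(\varphi_x-\varphi_y)^2$. The terms with $y\in B$ sum to at most $C\sum_{y\in B}(\varphi_y-\varphi_z)^2$.

For $y\notin B$, keep $\sigma_x=-i$ and vary the other parameters in $B$. By Cramer's rule, $G_{xy}\det(G^0G^{-1})$ is affine in each of them. The determinant is bounded when they lie in $[-1,1]$, since $\|G^0_{BB}\|\le1$. Equivalence of norms on this finite-dimensional space of polynomials gives
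$$|G^0_{xy}|^2\le C\int_{[-1,1]^{B\setminus\{x\}}}|G_{xy}|^2\,d\sigma .$$
The single-site law dominates $\rho/2$, which is bounded below on $[-1,1]$. So the terms with $y\notin B$ contribute at most $C\,\mathbb E\,n_x(1)$ to $\mathbb Ee^0_x$. Summing over $z$ proves (17).

**Conclusion.** By (15)–(17), on $[\eta,p_0]$,
$$-F'(p)\le\frac{CF(p)}{p\,M(p)}+CD(\varphi).$$
Gronwall's inequality gives
$$F(0)\le CD(\varphi)\exp\Big(C\int_0^{\log(1/\eta)}(1+s)^{-1/\alpha}\,ds\Big).$$
Let $\Lambda\uparrow\mathbb Z^d$ and choose $\varphi$ as in the proof of Theorem 2. ∎
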